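# Maximal algebraic subgroups of Cremona groups beyond the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanc proved that every algebraic subgroup of the plane Cremona group lies in a maximal one, and he classified the maximal ones. We show that for every $n\ge3$ there is a *finite* subgroup of $\mathrm{Bir}(\mathbb P^n)$ that lies in no maximal algebraic subgroup. We also classify all maximal algebraic subgroups of $\mathrm{Bir}(\mathbb P^3)$ of dimension at least two, with no connectedness assumption. Every reductive subgroup of $\mathrm{Bir}(\mathbb P^3)$ of dimension at least two lies in one of them, and this dimension bound is sharp.

## 1. Introduction

We work over $\mathbb C$ and write $\mathrm{Cr}_n=\mathrm{Bir}(\mathbb P^n)$. *Maximal* means maximal among all algebraic subgroups, and *maximal connected* means maximal among the connected ones. Reductive groups may be disconnected or finite.

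### Known results

Blanc [Bl] proved that every algebraic subgroup of $\mathrm{Cr}_2$ is contained in a maximal one. He classified the maximal ones, with a generalisation to higher dimension in view. They are $\mathrm{Aut}(\mathbb P^2)$, $\mathrm{Aut}(\mathbb P^1\times\mathbb P^1)$, $\mathrm{Aut}(\mathbb F_m)$ for $m\ge2$, and explicit groups whose identity component is a torus of dimension $0$, $1$ or $2$.

In higher dimension the known results mostly concern connected groups.

* Umemura [U], completing work of Enriques and Fano, classified the maximal connected subgroups of $\mathrm{Cr}_3$. Every connected algebraic subgroup lies in one of them. Blanc, Fanelli and Terpereau [BFT] gave a modern treatment.
* For $n\ge4$, some connected algebraic subgroups of $\mathrm{Cr}_n$ lie in no maximal connected one. This is due to Fanelli–Floris–Zimmermann [FFZ] for $n\geq5$ and to Kollár [K] for $n=4$. It follows work of Fong [F] and Fong–Zikas [FZ] on irrational ruled varieties. All these examples come from a unipotent radical that can be enlarged indefinitely.
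* Some individual disconnected subgroups of $\mathrm{Cr}_3$ have been studied, notably the normalisers of three-dimensional tori by Cheltsov–Dubouloz–Kishimoto [CDK].

To my knowledge, it was open whether Blanc's existence theorem holds in $\mathrm{Cr}_3$, and whether it holds for finite subgroups of $\mathrm{Cr}_n$ for any $n\ge3$. There was also no classification of disconnected maximal subgroups beyond the plane.

### New results

**Theorem A.** *For every $n\ge3$, the group $\mathrm{Cr}_n$ has a finite subgroup $G\cong(\mathbb Z/3)^n\rtimes\mathbb Z/6$ that is not contained in any maximal algebraic subgroup. It also has a one-dimensional reductive subgroup with this property.*

For $n=3$, the group $G$ has order $162$. It is generated by the diagonal group $\mu_3^3$, the cyclic permutation of $x_1,x_2,x_3$, and an involution $x_i\mapsto\varphi/x_i$, where $\varphi$ is a suitable rational function of degree zero.

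The classification uses the following notation.

* $Q$ is the smooth quadric threefold, and $\mathrm{Fl}$ is the flag variety of $\mathrm{PGL}_3$.
* $A_{a,b}$ is the group of automorphisms of $\mathbb P(\mathcal O\oplus\mathcal O(a,b))$ preserving the fibration over $\mathbb P^1\times\mathbb P^1$.
* For a finite group $F\subset \mathrm{SL}_2$, $N_F$ is the image of $\mathrm{SL}_2\times N_{\mathrm{SL}_2}(F)$ acting on the rational threefold $\mathrm{SL}_2/F$ by left and right translations.
* Put $\Lambda=\mathbb Z^2$. Up to conjugacy, $\mathrm{GL}(\Lambda)$ has two maximal finite subgroups. The *square* group consists of the signed permutation matrices. The *hexagonal* group has order $12$ and contains a rotation $\omega$ of order $3$.
* Let $W$ be one of these two groups, and let $\delta:\mathbb P^1\to\Lambda_{\mathbb Q}/\Lambda$ be finitely supported with sum zero. In §7 we define a subgroup $G(W,\delta)\subset\mathrm{Cr}_3$. It is an extension by $\mathbb G_m^2$ of the stabiliser of $\delta$ in $W\times\mathrm{PGL}_2$.

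**Theorem B.** *Up to conjugacy, the disconnected maximal algebraic subgroups of $\mathrm{Cr}_3$ of dimension at least $2$ are exactly the following.*

1. *$\mathrm{Aut}((\mathbb P^1)^3)$, $\mathrm{Aut}(\mathrm{Fl})$, $A_{a,a}$ for $a\ge1$, and $A_{a,-a}$ for $a\ge2$.*
2. *$\mathrm{PGL}_2\times\Phi\subset\mathrm{Cr}_1\times\mathrm{Cr}_2$, where $\Phi$ is maximal in $\mathrm{Cr}_2$ and $\Phi^\circ$ is a possibly trivial torus.*
3. *$\mathrm{PGL}_2\times\mathrm{Aut}(C,\iota)$, acting on $(\mathbb P^1\times\mathbb P^1\times C)/(\mathrm{swap},\iota)$. Here $C$ is a curve of genus at least $1$, $\iota$ is an involution with $C/\iota\cong\mathbb P^1$, and $\mathrm{Aut}(C,\iota)$ is its centraliser.*
4. *$N_F$, where $F$ is binary dihedral of order at least $8$, binary tetrahedral, or cyclic of odd order at least $3$.*
5. *The two groups $\mathbb G_m^3\rtimes(\mathfrak S_4\times\mathbb Z/2)$ given by the root lattice $A_3$ and its dual.*
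6. *$G(W,\delta)$ in three cases:*
   * *(a) $W$ is square, $2\delta=0$, $|\mathrm{supp}\,\delta|\ge4$, and neither coordinate of $\delta$ vanishes identically;*
   * *(b) $W$ is hexagonal, $2\delta=0$, $|\mathrm{supp}\,\delta|\ge4$, and $\delta\circ\gamma=\omega\delta$ for some $\gamma\in\mathrm{PGL}_2$;*
   * *(c) $W$ is hexagonal, $\omega\delta=\delta$, and $|\mathrm{supp}\,\delta|\ge3$.*

*Two of these groups are conjugate only when their data are equivalent. Here $\Phi$ and $F$ are taken up to conjugacy, $(C,\iota)$ up to isomorphism, and $\delta$ up to $W\times\mathrm{PGL}_2$.*

*The connected maximal algebraic subgroups are those groups of Umemura's list that are not identity components of groups above.*

*Every reductive subgroup of $\mathrm{Cr}_3$ of dimension at least $2$ is contained in a maximal algebraic subgroup.*

By Theorem A, the last assertion fails in dimensions $0$ and $1$. We do not classify the maximal subgroups of those two dimensions. Proposition 8.1 shows that the one-dimensional ones already encode all double planes of general type.

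Our starting point is a structure theorem valid for all $n$.

**Theorem C.** *Let $G\subset\mathrm{Cr}_n$ be maximal or maximal connected. Then either $G$ is reductive, or it has a dense orbit on which every regular function is constant.*

## 2. Vector subgroups

We often regard birational maps as automorphisms of the function field $K$. We write $N(H)$ for the normaliser of $H$ in the Cremona group. We use the following standard facts freely.

* An algebraic subgroup of $\mathrm{Cr}_n$ is linear and acts regularly on a smooth projective model. If one algebraic subgroup normalises another, their product is algebraic. See [Bl, §2] and [BF, §2].
* A torus $T\subset\mathrm{Cr}_n$ acts, birationally, by translations on a product $T\times Y$ [R].
* Call $V\cong\mathbb G_a^m$, $m\ge1$, a *vector subgroup*, and put $L=K^V$. Then $K=L(x_1,\dots,x_r)$, and $V$ acts by translations spanning $L^r$ over $L$ [R]. Consequently $N(V)$ preserves $L$ and is affine in the $x_i$.

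If $G$ lies in a non-reductive algebraic subgroup, then $G$ normalises a vector subgroup, namely the centre of the unipotent radical of the larger group.

A rational function is *$G$-finite* if its translates span a finite-dimensional space. This property depends only on $G^\circ$.

**Lemma 2.1.** *Let an algebraic subgroup $G$ normalise a vector subgroup $V$, and put $L=K^V$.*

1. *If $L$ contains a nonconstant $G$-finite function, then $G$ is not maximal and $G^\circ$ is not maximal connected.*
2. *If $G^\circ$ is a torus, then $G$ commutes with a one-dimensional torus.*

*Proof.* (1) This is the mechanism behind [FZ, FFZ, K]. Choose a finite-dimensional $G$-stable space $E$ with $\mathbb C\subsetneq E\subset L$. The spans of $E^j\cdot V\subset L^r$ are vector subgroups normalised by $G$. Their dimensions are unbounded.

(2) Put $T=G^\circ$. Choose $T$-eigenvectors $\partial_1,\dots,\partial_r\in\mathrm{Lie}\,V$ forming an $L$-basis of $L^r$, and coordinates $x_i$ dual to them. Write $K=K^T(t_1,\dots,t_s)$ with the $t_j$ eigenfunctions.

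Expand $x_i$ as an iterated Laurent series in the $t_j$, and keep only the term whose weight is opposite to that of $\partial_i$. The derivations are homogeneous, so these terms are still coordinates dual to the $\partial_i$. Their common zero locus is a $T$-invariant point of the affine space $\mathbb A^r_L$.

The barycentre of its finitely many $G$-translates is $G$-invariant. The homotheties about this point commute with $G$. ∎

*Proof of Theorem C.* Suppose that $G$ is not reductive, and let $V$ be a minimal normal vector subgroup. All elements of $K^{G^\circ}\subset K^V$ are $G$-finite. By Lemma 2.1 they are constant, so $G$ has a dense orbit $O$. For the same reason $\mathcal O(O)^V=\mathbb C$.

Let $E$ be the space of $f\in\mathcal O(O)$ such that $v(f)-f$ is constant for all $v\in V$. Then $E/\mathbb C$ is a $G$-submodule of the irreducible module $V^*$. If $\mathcal O(O)\neq\mathbb C$, this submodule is nonzero, since $V$ is unipotent. So $E/\mathbb C=V^*$, and the coordinates $x_i$ can be chosen in $E$. Thus
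$$G\subset\bar G\times\mathrm{Aff}_r\subsetneq\bar G\times\mathrm{PGL}_{r+1},$$
where $\bar G$ is the image of $G$ in $\mathrm{Aut}(K^V)$. This is a contradiction. ∎

## 3. An involution that determines a fibration

Let $Y$ be a smooth projective rational variety with function field $k$. Let $D\subset Y$ be a smooth prime divisor such that $K_Y+\frac14D$ is ample. The pair $(Y,D)$ is canonical. Hence, for $4\mid q$, a rational $q$-canonical form $\eta$ lies in $H^0(Y,q(K_Y+\frac14D))$ if and only if
$$\mathrm{ord}_D\,\eta\ge-q/4\quad\text{and}\quad \mathrm{ord}_w\,\eta\ge0\ \text{ for every other divisorial valuation } w \text{ of } k.\tag{3.1}$$

The next lemma is a variant of Sarkisov's $4K+\Delta$ criterion [S]. We give a direct proof.

**Lemma 3.1.** *Let $\sigma$ be an automorphism of $k(y)$ preserving $k$ and $\mathrm{ord}_D$. Suppose that $\sigma(y)=\varphi/y$, with $\varphi\in k$ and $\mathrm{ord}_D\,\varphi=1$. Then every algebraic subgroup $H\subset\mathrm{Aut}_{\mathbb C}\,k(y)$ containing $\sigma$ preserves $k$.*

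We first recall logarithmic orders. Let $v$ be a positive multiple of a divisorial valuation $\mathrm{ord}_E$ on a function field of dimension $d$. Choose a uniformiser $s_1$, and units $s_2,\dots,s_d$ whose residues form a transcendence basis. Put
$$\omega_v=d\log s_1\wedge\dots\wedge d\log s_d,\qquad \lambda_v(b\,\omega_v^q)=v(b).$$
The following properties are standard:

* if $v=\mathrm{ord}_E$, then $\lambda_v(\theta)=\mathrm{ord}_E\,\theta+q$ for every $q$-canonical form $\theta$;
* $\lambda_v$ is unchanged when $v$ is extended to a finite extension field;
* $\lambda_v(d\log g_1\wedge\dots\wedge d\log g_d)\ge0$ for all nonzero functions $g_i$.

*Proof of Lemma 3.1.* Let $H$ act regularly on a smooth projective model $X$ of $k(y)$. Choose a very ample complete linear system preserved by $H$. Let $M,M'$ be general members, and let $m>0$ be their degree on the generic fibre $\mathbb P^1_k$ of $X\dashrightarrow Y$. We claim that the ratios of sections of the multiples of
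$$B=K_X+\tfrac2mM$$
generate exactly $k$. Since $H$ preserves the class of $B$, this proves the lemma.

On a resolution of $X\dashrightarrow Y$, the pull-back of $B$ has degree at most $0$ on a general fibre. So all these ratios belong to $k$. It remains to construct enough sections.

On $\mathbb P^1_k$, the divisors $M,M'$ are given by coprime monic polynomials $F,F'\in k[y]$ of degree $m$. Let $y_i$ and $y'_j$ be their roots, which are nonzero, and put $z_{ij}=(y-y_i)/(y-y'_j)$. The relative form
$$\theta_0=\prod_{i,j}d\log z_{ij}=\pm\,\frac{\mathrm{Res}(F,F')}{(FF')^m}\,(dy)^{m^2}$$
is defined over $k$. Take $4\mid l$, put $q=lm^2$, and let $\eta\in H^0(Y,q(K_Y+\frac14D))$. We show that $\theta=\eta\otimes\theta_0^l$ is a section of $qK_X+lm(M+M')\sim qB$. The ratios of such $\eta$ generate $k$, so this proves the claim.

Let $E\subset X$ be a prime divisor and put $v=\mathrm{ord}_E$. If $v$ is trivial on $k$, the formula for $\theta_0$ gives the required bound on the pole.

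Otherwise $v|_k=ew$, with $w$ a normalised divisorial valuation and $e\ge1$ an integer. We prove that $\lambda_v(\theta)\ge q$. Extend $v$ to the field obtained by adjoining the roots. Then
$$\lambda_v(\theta)=e\lambda_w(\eta)+l\sum_{i,j}\lambda_v(\omega_w\wedge d\log z_{ij}),\tag{3.2}$$
and every term of the sum is nonnegative. By (3.1), $\lambda_w(\eta)\ge q$ if $w\ne\mathrm{ord}_D$, and $\lambda_w(\eta)\ge3q/4$ if $w=\mathrm{ord}_D$. So only the case $w=\mathrm{ord}_D$, $e=1$ remains.

General members of the linear system have the same Newton polygon at $w$. Thus the numbers $r_i=v(y_i)$ and $r'_j=v(y'_j)$ form the same multiset. Since $\sigma$ preserves the system and $w$, this multiset is invariant under $r\mapsto1-r$. Put $\nu(t)=\#\{i:r_i>t\}$. Then $\nu(t)+\nu(1-t)=m$ for almost all $t$, so $\int_0^1\nu=m/2$.

Replacing $y$ by $\varphi/y$ changes neither this multiset nor the forms $\omega_w\wedge d\log z_{ij}$. Since $v(y)$ is an integer, we may therefore assume $v(y)\le0$. When $r_i,r'_j>0$, the function
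$$\epsilon=z_{ij}-1=\frac{y'_j-y_i}{y-y'_j}$$
satisfies $v(\epsilon)\ge\min(r_i,r'_j)>0$. As $d\log z_{ij}=(\epsilon/z_{ij})\,d\log\epsilon$, the corresponding term of the sum in (3.2) is at least $\min(r_i,r'_j)$. That sum is therefore at least
$$\int_0^\infty\nu(t)^2\,dt\ \ge\ \Big(\int_0^1\nu(t)\,dt\Big)^2=\frac{m^2}4 .$$
Hence $\lambda_v(\theta)\ge3q/4+q/4=q$. ∎

## 4. Proof of Theorem A

### The construction

**Lemma 4.1.** *Let a finite group $\Gamma$ act faithfully on a smooth projective rational variety $Y$ of dimension at least $2$. There is a $\Gamma$-invariant function $\varphi$ with $\mathrm{div}\,\varphi=D-2D'$, where $D$ is a smooth prime divisor not contained in $D'$, the class $K_Y+\frac14D$ is ample, and $\mathrm{Aut}(Y,D)=\Gamma$.*

*Proof.* Let $A$ be a large multiple of an ample Cartier divisor on $Y/\Gamma$. Take general sections $s$ of $2A$ and $s'$ of $A$, pull them back to $Y$, and put $\varphi=s/s'^2$. By Bertini's theorem, only the last assertion needs proof.

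The automorphisms of $Y$ fixing the pull-back of the class of $A$ form a linear algebraic group. Its dimension $a$ does not depend on the multiple taken. Let $g$ be an element of this group outside $\Gamma$. For general points $p_1,\dots,p_{a+2}$, the points $p_i$ and $gp_i$ have $2a+4$ distinct images in $Y/\Gamma$.

We may assume that sections of $2A$ take arbitrary values at any $2a+4$ points. Then the condition that $g^*s$ be proportional to $s$ has codimension at least $a+1$. So a general $s$ satisfies it for no such $g$. ∎

Take $n$ variables $x_1,x_2,x_3,y_3,\dots,y_{n-1}$, and put $y_n=x_3$. Define
$$k_2=\mathbb C(x_1/x_3,\,x_2/x_3),\qquad k_j=k_{j-1}(y_j)\quad(3\le j\le n).$$
Thus $\mathrm{Aut}_{\mathbb C}\,k_n=\mathrm{Cr}_n$. Let $E=\mu_3^n\rtimes\langle c\rangle$, where $\mu_3^n$ acts diagonally on the $n$ variables and $c$ permutes the $x_i$ cyclically. This group preserves every $k_j$.

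We define an involution $\sigma$ on the fields $k_j$ successively. We write $\Gamma_j\subset\mathrm{Aut}\,k_j$ for the group generated by $\sigma$ and the image of $E$.

On $k_2$, put $\sigma(x_i/x_3)=x_3/x_i$. Given $\Gamma_{j-1}$, let it act on a smooth projective model of $k_{j-1}$, choose $\varphi_j$ by Lemma 4.1, and put
$$\sigma(y_j)=\varphi_j/y_j .$$
At the last step this gives $\sigma(x_i)=\varphi_n/x_i$ for all three $i$.

The $\varphi_j$ are invariant, so $\sigma$ is an involution that commutes with $c$ and inverts $\mu_3^n$. In particular each $\Gamma_j$ is finite, of order twice a power of $3$. Our group is
$$G=\Gamma_n\cong(\mathbb Z/3)^n\rtimes\mathbb Z/6 .$$

### Overgroups

Let $T_2$ be the diagonal two-dimensional torus acting on $k_2$. For $j\ge3$, let $T_j$ be the torus $y_j\mapsto\lambda y_j$ acting on $k_j$ over $k_{j-1}$. Conjugation by $\sigma$ inverts each $T_j$.

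**Lemma 4.2.** *Every algebraic subgroup $H\subset\mathrm{Aut}\,k_j$ containing $\Gamma_j$ normalises $T_j$, and $H^\circ$ is a torus.*

*Proof.* Let $j=2$. The group $\Gamma_2$ acts on the sextic del Pezzo surface $S_6$. It contains the $3$-torsion of $T_2$, and an element rotating the hexagon of lines with order $6$. So the invariant Picard rank is $1$, and every orbit has at least $6$ points.

An equivariant Sarkisov link from $S_6$ must start by blowing up an orbit of fewer than $6$ points ([I, Theorem 2.6], [DI, §7]). Hence every equivariant birational map from $S_6$ to a $\Gamma_2$-Mori fibre space is an isomorphism.

The group $H$ acts on a del Pezzo surface or a conic bundle $S'$ [Bl, §2]. Run the $\Gamma_2$-minimal model program on $S'$, over the base in the conic bundle case. It must end with $S_6$. Thus $S'$ is a del Pezzo surface, obtained from $S_6$ by blowing up an invariant set of fewer than $6$ points. This set is empty. So $H\subset\mathrm{Aut}(S_6)$, whose identity component is $T_2$.

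Let $j\ge3$, and write $k,y,\varphi$ for $k_{j-1},y_j,\varphi_j$. By Lemma 3.1, $H$ preserves $k$. Let $H_v\subset\mathrm{PGL}_2(k)$ be the kernel of its action on $k$. It contains $\mu_3\subset T_j$, whose two fixed points $0,\infty$ are exchanged by $\sigma$.

A nontrivial unipotent radical of $H_v$ would have a unique fixed point on $\mathbb P^1_k$. This point would be invariant under both $\mu_3$ and $\sigma$, which is impossible. So $H_v$ is reductive.

Suppose that $H_v$ is $\mathfrak A_4$, $\mathfrak S_4$, $\mathfrak A_5$ or $\mathrm{PGL}_2(\mathbb C)$. Over $\bar k$ it is conjugate to a group of constant matrices. Its centraliser is trivial, so the conjugation is defined over $k$. In the new coordinate, the normaliser of $H_v$ also acts by constant Möbius transformations. Diagonalising $\mu_3$, we may take this coordinate to be $by$ with $b\in k^*$. Then $by\cdot\sigma(by)=b\,\sigma(b)\,\varphi$ is constant. But its order along $D$ is odd, a contradiction.

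Hence $H_v$ is cyclic, dihedral, $\mathbb G_m$ or $\mathbb G_m\rtimes\mathbb Z/2$. In each case it has a characteristic subgroup that contains $\mu_3$ and is cyclic or a torus. The fixed points of this subgroup are $0$ and $\infty$. So $H$ preserves $\{0,\infty\}$ and normalises $T_j$.

By induction, the image of $H^\circ$ in $\mathrm{Aut}\,k$ is a torus. Therefore $H^\circ$ has no nontrivial unipotent element and is a torus. ∎

### No overgroup is maximal

Write $k,y,\varphi,T,\Gamma$ for $k_{n-1},y_n,\varphi_n,T_n,\Gamma_{n-1}$. Let $(Y,D)$ be the pair used to choose $\varphi$.

Suppose that $H\supset G$ is maximal. By Lemma 4.2, $H$ normalises $T$, so $T\subset H$. Put $P=k^*/\mathbb C^*$, a torsion-free group. Then
$$N(T)/T=P\rtimes(\{\pm1\}\times\mathrm{Aut}\,k).$$

**Step 1: $H/T$ acts faithfully on $k$.** The elements of $H_v$ commuting with $T$ form a finite extension of $T$ inside $k^*$, so they form $T$ itself.

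Suppose that $\tau\in H_v\setminus T$. Then $\tau(y)=a/y$ with $a\in k^*$, and $H_v=T\cup\tau T$. Put $\psi=a/y^2$. We have $\psi=\tau(u)/u$ for every $u\in k^*y$. The group $E$ preserves $k^*y$ and normalises the coset $\tau T$, so it multiplies $\psi$ by constants. Hence commutators in $E$ fix $\psi$.

Let $\zeta$ be a primitive cube root of unity. The commutator of $c$ and $\mathrm{diag}(1,\zeta,\zeta^2)$ is an element of order $3$ in $T$. It does not fix $a/y^2$, a contradiction.

Thus $\Gamma'=H/T$ is an algebraic subgroup of $\mathrm{Aut}\,k$ containing $\Gamma$. It acts on $T$ by a character $\varepsilon:\Gamma'\to\{\pm1\}$, with $\varepsilon(\sigma)=-1$.

**Step 2: $\Gamma'$ is finite, with Sylow $2$-subgroup $\langle\sigma\rangle$.** Let $g\in\Gamma'$ commute with $\sigma$. Lift it to $h\in H$, and write $h(y)=by^{\pm1}$. Since $\varphi=y\,\sigma(y)$ and $h$ commutes with $\sigma$ modulo $T$, we get
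$$g(\varphi)\in\mathbb C^*\,b\,\sigma(b)\,\varphi^{\pm1}.$$
The valuation $w=\mathrm{ord}_D\circ g^{-1}$ is $\sigma$-invariant, and $w(g(\varphi))=1$. Hence $w(\varphi)$ is odd.

By adjunction $D$ is of general type, while exceptional divisors over $Y$ are uniruled. So $w$ is the valuation of a divisor on $Y$. As $\mathrm{div}\,\varphi=D-2D'$, we obtain $w=\mathrm{ord}_D$.

By (3.1), $g$ now acts on the section ring of the ample class $K_Y+\frac14D$. Thus $g\in\mathrm{Aut}(Y,D)=\Gamma$. We have shown that the centraliser of $\sigma$ in $\Gamma'$ lies in $\Gamma$.

By Lemma 4.2, $\Gamma'^\circ$ is a torus. The involution $\sigma$ has finitely many fixed points on it, so acts by inversion. Its $2$-torsion therefore lies in $\Gamma\cap\ker\varepsilon$, which has odd order. So $\Gamma'$ is finite.

In a $2$-group strictly containing $\langle\sigma\rangle$, the centraliser of $\sigma$ has order divisible by $4$. Since $4\nmid|\Gamma|$, the subgroup $\langle\sigma\rangle$ is a Sylow subgroup of $\Gamma'$.

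**Step 3: enlarging $H$.** By Lemma 4.2, $\Gamma'$ normalises $T_{n-1}$. Choose a prime $p\nmid|\Gamma'|$, let $A\neq1$ be the $p$-torsion of $T_{n-1}$, and put
$$\Gamma''=A\rtimes\Gamma'\subset\mathrm{Aut}\,k .$$
Extend $\varepsilon$ trivially on $A$, and let $P_\varepsilon$ be the $\Gamma''$-module $P$ twisted by $\varepsilon$. The subgroup $H/T\subset N(T)/T$ is the graph of a cocycle, with class $\alpha\in H^1(\Gamma',P_\varepsilon)$. We show that $\alpha$ extends to $\Gamma''$.

For $t\in A$, let $C_t=\Gamma'\cap t\Gamma't^{-1}$ be its centraliser in $\Gamma'$. The double coset formula [Br, III.9] reads
$$\mathrm{res}_{\Gamma'}\,\mathrm{cor}^{\Gamma''}_{\Gamma'}\,\alpha=\sum_{t\in A/\Gamma'}\mathrm{cor}^{\Gamma'}_{C_t}\big(t_*\,\mathrm{res}_{C_t}\alpha\big).$$

We claim that $t_*$ is the identity on $H^1(C_t,P_\varepsilon)$. We may assume $t\ne1$. By Step 2, every involution of $\Gamma'$ is conjugate to $\sigma$, so it inverts $t$. Hence $C_t$ has odd order, and $\varepsilon$ is trivial on it.

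Choose a smooth projective model $Y'$ of $k$ on which $T_{n-1}\Gamma'$ acts regularly. There is an exact sequence
$$0\to P\to\mathrm{Div}\,Y'\to\mathrm{Pic}\,Y'\to0 .$$
The middle term is a permutation module, so its $H^1$ vanishes. Thus $(\mathrm{Pic}\,Y')^{C_t}$ surjects onto $H^1(C_t,P)$. The element $t$ belongs to a connected group, so it acts trivially on $\mathrm{Pic}\,Y'$. This proves the claim.

It follows that
$$\mathrm{res}\,\mathrm{cor}\,\alpha=\sum_{t\in A/\Gamma'}[\Gamma':C_t]\,\alpha=|A|\,\alpha .$$
Since $|A|$ is prime to $|\Gamma'|$, the class $\alpha$ extends to $\Gamma''$. After adjusting by a coboundary, the cocycle itself extends.

The graph of the extended cocycle is a finite subgroup of $N(T)/T$. Its preimage in $N(T)$ is an algebraic group containing $H$ with index $|A|>1$. This contradicts the maximality of $H$.

So $G$ lies in no maximal algebraic subgroup. The same then holds for the one-dimensional reductive group $GT$. ∎

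## 5. Non-reductive subgroups of $\mathrm{Cr}_3$

From now on $n=3$. We use Blanc's theorem as recalled in §1, and the following part of the connected classification ([U], [BFT, §§1.2–1.3]).

**(U)** *Every connected algebraic subgroup of $\mathrm{Cr}_3$ lies in a maximal connected one. The identity components of the groups in families 1 and 3 of Theorem B are maximal connected.*

In [BFT], family 3 appears as the Umemura quadric fibrations $x_0^2-x_1x_2=g(t)$.

**Proposition 5.1.** *Let $G\subset\mathrm{Cr}_3$ be non-reductive. Assume that $G$ is maximal or that $G^\circ$ is maximal connected. Then $G$ is connected or is conjugate to $A_{a,a}$ with $a\ge1$.*

*Proof.* It suffices to embed $G$ in a connected algebraic subgroup or in some $A_{a,a}$ with $a\geq0$. Indeed, $A_{a,a}$ has two components, and $A_{0,0}$ is reductive.

Let $V$ be a normal vector subgroup, with generic orbits of dimension $r$. By Lemma 2.1, the quotient by $V$ has a dense $G$-orbit $Y$, and $\mathcal O(Y)=\mathbb C$. The stabiliser $G_y$ of a general point of $Y$ acts affinely on the fibre $\mathbb A^r$. So $G$ acts on the model $X=G\times^{G_y}\mathbb A^r$, which is an affine bundle over $Y$.

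If $r=3$, then $G\subset\mathrm{Aff}_3$. If $r=2$, then $Y=\mathbb P^1$, and $G$ acts on the projective completion of $X$. The fibration-preserving automorphisms of a $\mathbb P^2$-bundle over $\mathbb P^1$ form a connected algebraic group.

Let $r=1$. By Enriques' theorem, $Y$ is an open $G^\circ$-orbit in $\mathbb P^2$ or in some $\mathbb F_m$. If $G^\circ$ fixes a point of $\mathbb P^2$, pass to $\mathbb F_1$. The complement of $Y$ contains no curve that moves in a linear system. In particular there is no fixed point on $\mathbb F_m$, since its fibre would be invariant.

Thus $Y$ is $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$, or the total space $Y_m$ of $\mathcal O_{\mathbb P^1}(m)$ with $m\ge1$. The last surface is $\mathbb P(1,1,m)$ minus a point.

The bundle $X$ is a torsor under a line bundle $\mathcal L$, with class $\xi\in H^1(Y,\mathcal L)$. We have $0\ne V\subset H^0(Y,\mathcal L)$. The automorphism group $\mathcal A\supset G$ of this affine bundle is algebraic, because $Y$ has a normal projective completion with finite complement to which its automorphisms extend. It is an extension by $H^0(Y,\mathcal L)$ of the stabiliser of $\xi$ in the automorphism group of the pair $(Y,\mathcal L)$.

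On $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$, a line bundle with a nonzero section has $H^1=0$. So $\mathcal A$ is connected unless $\mathcal L=\mathcal O(a,a)$, in which case $\mathcal A\subset A_{a,a}$.

On $Y_m$, the bundle $\mathcal L$ is the pull-back of some $\mathcal O(b)$, and
$$H^1(Y_m,\mathcal L)=\bigoplus_{j\ge0}H^1(\mathbb P^1,\mathcal O(b-jm)).$$
The automorphism group of $(Y_m,\mathcal L)$ is connected. It is generated by $\mathrm{SL}_2$, the fibrewise translations of $Y_m$, and the torus $\mathbb G_m^2$ of homotheties of $\mathcal L$ and $Y_m$. So we may assume $\xi\ne0$.

Since $G$ is transitive on $\mathbb P^1$, we may assume after conjugation that $\xi$ is $\mathrm{SL}_2$-invariant. Then $\xi$ spans the summand with $b-jm=-2$. Translations fix $\xi$, since all summands with smaller $j$ vanish. The torus $\mathbb G_m^2$ acts on $\xi$ by a character of weight one in the homotheties of $\mathcal L$, and such a character has connected kernel. Hence the stabiliser of $\xi$ is connected, and so is $\mathcal A$. ∎

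## 6. Reductive subgroups with a simple factor

Call a reductive group *non-toral* if its identity component is not a torus.

**Proposition 6.1.** *Every non-toral reductive subgroup $G\subset\mathrm{Cr}_3$ is conjugate to a subgroup of one of the following:*

* *(a) $\mathrm{PGL}_2\times\Phi$, with $\Phi$ maximal in $\mathrm{Cr}_2$;*
* *(b) the automorphism group of $(\mathbb P^1)^3$, $\mathbb P^3$, $Q$ or $\mathrm{Fl}$; the group $\mathrm{GL}_3/\mu_m$ acting on $\mathbb C^3/\mu_m$; or $A_{a,b}$ with $a\ge1$;*
* *(c) a group of family 3;*
* *(d) $N_F$, with $F$ non-cyclic or cyclic of odd order at least $3$.*

*Proof.* Let $S$ be a simple factor of $G^\circ$. The homogeneous spaces $S/H$ of dimension at most $3$ under simple groups are classically known. They are listed in the table below.

The generic orbit of $S$ is a form of some $S/H$ over $K^S$. It corresponds to a torsor $Z$ under $\Omega=N_S(H)/H$. The centraliser of $S$ in $\mathrm{Cr}_3$ is the group of $\Omega$-equivariant birational maps of $Z$. An outer automorphism of $S$ preserves the conjugacy class of $H$ only when $S/H=\mathrm{Fl}$. Finally, $K^S$ is rational and $\mathbb G_m$-torsors over it are trivial. This gives the normalisers.

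| Case | Generic orbit of $S$ | $N(S)$ |
|---|---|---|
| (i) | $\mathbb P^1$ | $\mathrm{PGL}_2\times\mathrm{Cr}_2$ |
| (ii) | $\mathbb P^2$, or $\mathbb P^2$ minus a conic | $S\times\mathrm{PGL}_2$, acting on $\mathbb P^2\times\mathbb P^1$ |
| (iii) | $\mathbb P^1\times\mathbb P^1$ minus the diagonal | $\mathrm{PGL}_2\times\mathrm{Aut}(C,\iota)$, for a double cover $C\to\mathbb P^1$ |
| (iv) | $(\mathbb C^2\setminus0)/\mu_m$ | $S\cdot(\mathbb C(t)^*\rtimes\mathrm{PGL}_2)$ |
| (v) | $\mathbb P^3$, $Q$, $\mathrm{Fl}$, $(\mathbb C^3\setminus0)/\mu_m$ | $S$, $S$, $\mathrm{Aut}(\mathrm{Fl})$, $\mathrm{GL}_3/\mu_m$, respectively |
| (vi) | $\mathrm{SL}_2/F$ | $N_F$ |

*Suppose first that $S$ is normal in $G$.* Cases (i), (ii) and (v) give (a) or (b), using Blanc's theorem in case (i).

In case (iii), if $C$ is disconnected then $N(S)\subset\mathrm{Aut}((\mathbb P^1)^3)$. If $C\cong\mathbb P^1$, then $N(S)$ is the subgroup $\mathrm S(\mathrm O_3\times\mathrm O_2)$ of $\mathrm{Aut}(Q)$, where $Q=\{x_0^2-x_1x_2=uv\}$. Otherwise we get (c).

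In case (iv), $G$ commutes with $\Omega=\mathbb G_m$. It acts on the quotient $\mathbb P^1\times\mathbb P^1$ through $\mathrm{PGL}_2^2$. Take a smooth projective $G\Omega$-model $\pi:X\to\mathbb P^1\times\mathbb P^1$. Let $D_\infty$ be the closure of the point at infinity of the generic fibre.

The weight-one part of $\pi_*\mathcal O(D_\infty)$ is an equivariant coherent sheaf of rank one. Its double dual is an equivariant line bundle. So $G$ is conjugate into some $A_{m,b}^\circ$.

In case (vi), if $F$ is central then $N_F$ acts on the compactification $Q$ of $\mathrm{SL}_2$, or on the compactification $\mathbb P^3$ of $\mathrm{PGL}_2$.

If $F=\mu_{2a}$ with $a\ge2$, then $N_F\subset A_{a,-a}$. Indeed, the diagonal $\mathrm{SL}_2$ in $A_{a,-a}$ has generic stabiliser $\mu_{2a}$. It commutes with the fibrewise $\mathbb G_m$ and with a lift of the exchange of factors. Together these give all of $\Omega\cong\mathbb G_m\rtimes\mathbb Z/2$. The remaining groups $F$ give (d).

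*Suppose now that $S$ is not normal in $G$.* Then $S$ commutes with a conjugate simple factor $S'$. By the table, we are in case (i), in case (iv), or in case (vi) with $F$ central.

In case (i), $S$ and $S'$ act on two factors of $(\mathbb P^1)^3$. The product of all $G$-conjugates of $S$ is $\mathrm{PGL}_2^2$ or $\mathrm{PGL}_2^3$. Its normaliser lies in $\mathrm{Aut}((\mathbb P^1)^3)$.

In case (iv), $G^\circ\subset A_{m,b}$ as above, and $|b|=m$ because $S$ and $S'$ are conjugate. The centraliser of $SS'$ is $\Omega$. So $N(SS')$ is generated by $SS'\Omega$ and the exchange of factors, and it lies in $A_{m,b}$.

In case (vi), $N(SS')$ is generated by the two-sided translations and inversion. Inversion acts linearly on $Q$ or $\mathbb P^3$, by taking adjugate matrices. ∎

Every group in (a)–(d) is connected or belongs to families 1–4, with two exceptions:
$$\mathrm{PGL}_2\times\mathrm{Aut}(\mathbb P^1\times\mathbb P^1)\subset\mathrm{Aut}((\mathbb P^1)^3),\qquad A_{1,-1}\subset\mathrm{PGL}_4 .\tag{6.1}$$
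The second group is the stabiliser of a pair of skew lines.

**Proposition 6.2.** *The groups of families 1–4 are maximal.*

*Proof.* **Families 1 and 3.** By (U), an overgroup has the same identity component. For $A_{a,a}$, apply Proposition 5.1. Each of the other groups is the full normaliser of its semisimple part, by the preceding proof.

**Family 2.** Let $H\supset\mathrm{PGL}_2\times\Phi$ be algebraic, and put $k=\mathbb C(\mathbb P^2)$. Then $\mathrm{Lie}\,H$ is a finite-dimensional $\mathrm{PGL}_2$-stable space of rational vector fields on $\mathbb P^1\times\mathbb P^2$. The union of their polar divisors is $\mathrm{PGL}_2$-invariant. Hence $\mathrm{Lie}\,H\subset(\mathfrak{sl}_2\otimes k)\oplus\mathrm{Der}\,k$.

Decomposing under $\mathfrak{sl}_2$ gives $\mathrm{Lie}\,H=(\mathfrak{sl}_2\otimes A)\oplus\mathfrak h_1$. Taking brackets shows that $A$ is a finite-dimensional subalgebra of $k$, so $A=\mathbb C$.

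Thus $H^\circ=\mathrm{PGL}_2\times H_1$, where $H_1\subset\mathrm{Cr}_2$ is normalised by $\Phi$. By maximality of $\Phi$, the group $H_1$ is the torus $\Phi^\circ$. So $\mathrm{PGL}_2$ is normal in $H$, and $H\subset\mathrm{PGL}_2\times\mathrm{Cr}_2$. Therefore $H=\mathrm{PGL}_2\times\Phi$.

**Family 4.** Let $G=N_F$, let $S$ be its simple factor, and put $\tilde F=N_{\mathrm{SL}_2}(F)$. A $G$-invariant fibration with $r$-dimensional fibres gives an $r$-dimensional $\tilde F$-stable subalgebra of $\mathfrak{sl}_2$. The group $\tilde F$ preserves no Borel subalgebra. So $r\ne2$. If $r=1$, the subalgebra belongs to a torus inverted by an element of $\tilde F$.

It follows that $G$ normalises no vector subgroup. Indeed, $r=1$ is impossible because no element of $\mathrm{Aff}_1$ inverts a torus. The case $r=3$ is impossible because $\mathrm{SL}_2$ has no dense orbit in a three-dimensional representation.

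So every overgroup of $G$ is reductive, and lies in a group $H$ of Proposition 6.1 that preserves no fibration over a curve. If $H$ is of type (d), its simple factor is $S$, so $H=G$.

Otherwise $H$ is of type (b). The actions of $\mathrm{SL}_2$ with a dense orbit through such groups are listed below. Here $V_i$ is the irreducible representation of dimension $i$. There is no such action through $\mathrm{GL}_3/\mu_m$.

| $H$ | Action | Generic stabiliser |
|---|---|---|
| $\mathrm{Aut}((\mathbb P^1)^3)$, $A_{a,-a}$ | diagonal | cyclic of even order |
| $\mathrm{Aut}(\mathbb P^3)$, $\mathrm{Aut}(Q)$, $\mathrm{Aut}(\mathrm{Fl})$ | $V_2^{\oplus2}$, $V_2^{\oplus2}\oplus V_1$, $V_2\oplus V_1$ | central |
| $\mathrm{Aut}(\mathbb P^3)$, $\mathrm{Aut}(Q)$ | $V_4$, $V_5$ | of order $12$, $24$ |
| $\mathrm{Aut}(\mathrm{Fl})$ | $V_3$ | quaternion of order $8$ |

The stabilisers in the first two rows do not occur in family 4. In the third row, the centraliser of $S$ in $H$ is trivial by Schur's lemma, whereas $\tilde F/F\ne1$. In the last row it has order at most $2$, whereas $\tilde F/F\cong\mathfrak S_3$. So none of these groups $H$ contains $G$. ∎

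## 7. Finite extensions of tori

### Dimension three

If $T=\mathbb G_m^3$, then $N(T)=T\rtimes\mathrm{GL}_3(\mathbb Z)$. The group $\mathrm{GL}_3(\mathbb Z)$ has four conjugacy classes of maximal finite subgroups [T]. Two of them give the torus normalisers in $\mathrm{Aut}((\mathbb P^1)^3)$ and $\mathrm{PGL}_2\times\mathrm{Aut}(S_6)$. The other two give family 5.

Let $G$ belong to family 5. It commutes with no nontrivial torus, so all its overgroups are reductive by Lemma 2.1. A proper overgroup would be non-toral, and so would lie in a reductive group of Proposition 6.1.

Among those groups, only $\mathrm{Aut}((\mathbb P^1)^3)$ has a three-dimensional torus whose normaliser has at least $48$ components. Its lattice is the standard cubic one, which is not a lattice of family 5. Hence $G$ is maximal.

### Dimension two: the groups $G(W,\delta)$

Let $T=\mathbb G_m^2$ act on $T\times\mathbb P^1$, with coordinates $(u_1,u_2,t)$ and cocharacter lattice $\Lambda$. Write $\mathrm{Div}^0=\mathbb C(t)^*/\mathbb C^*$ for the group of divisors of degree zero on $\mathbb P^1$. Then
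$$N(T)/T=(\Lambda\otimes\mathrm{Div}^0)\rtimes(\mathrm{GL}(\Lambda)\times\mathrm{PGL}_2).$$
This group acts affinely on $\Lambda_{\mathbb Q}\otimes\mathrm{Div}^0$, and each finite subgroup has a fixed point. This use of rational divisors is in the spirit of [AH].

An element $d=\sum d_p[p]$ of this space reduces modulo $\Lambda$ to a finitely supported function $\delta:\mathbb P^1\to\Lambda_{\mathbb Q}/\Lambda$ with sum zero. Every such function arises in this way. The stabiliser of $d$ maps isomorphically onto the stabiliser of $\delta$ in $\mathrm{GL}(\Lambda)\times\mathrm{PGL}_2$.

Define $G(W,\delta)$ to be the group of elements of $N(T)$ that fix $d$ and whose component in $\mathrm{GL}(\Lambda)$ lies in $W$. Its conjugacy class does not depend on the lift $d$. If $|\mathrm{supp}\,\delta|\ge3$, it is a finite extension of $T$.

For example, the involution $(u_1,u_2,t)\mapsto(f_1/u_1,f_2/u_2,t)$ has the unique fixed point $d=\frac12(\mathrm{div}f_1,\mathrm{div}f_2)$.

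The reductive groups of rank two in Proposition 6.1 have the following torus normalisers.

* **$\mathrm{Aut}(Q)$ and $\mathrm{Aut}(\mathrm{Fl})$.** Use the equations $u_1v_1+u_2v_2+1=0$ and $\sum x_iy_i=0$. The normalisers modulo $T$ map isomorphically onto the square and hexagonal groups, respectively. Both contain the involution above with $(f_1,f_2)=(t,-1-t)$. They are therefore the groups $G(W,\delta)$ in which $\delta$ takes each of the three nonzero $2$-torsion values exactly once.
* **$\mathrm{PGL}_2\times\Phi$, with $\Phi^\circ=\mathbb G_m$.** The image in $\mathrm{GL}(\Lambda)$ is diagonal, and there is a fixed point $d$ with first coordinate zero.
* **$N_F$, with $F$ cyclic of odd order.** The normaliser modulo $T$ is $(\mathbb Z/2)^2$ and embeds in $\mathrm{GL}(\Lambda)$. Write $\mathrm{SL}_2=\{z_1z_4-z_2z_3=1\}$ and $t=z_1z_4$. The element $-1$ is $(z_1,z_2,z_3,z_4)\mapsto(z_4,-z_3,-z_2,z_1)$. The corresponding $f_i$ are monomials in $t$ and $t-1$ up to sign, so $|\mathrm{supp}\,\delta|\le3$.

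### Dimension two: classification

**Lemma 7.1.** *Every algebraic group $G$ with $G^\circ=T$ is conjugate into some $G(W,\delta)$ in which either $2\delta=0$, or $W$ is hexagonal and $\omega\delta=\delta$.*

*Proof.* The finite group $\Gamma=G/T$ embeds in $\mathrm{GL}(\Lambda)\times\mathrm{PGL}_2$ and fixes some $d$. Let $\rho$ be the projection to $\mathrm{GL}(\Lambda)$, and choose a maximal finite group $W\supset\rho(\Gamma)$. Let $\Gamma_p$ be the stabiliser of $p\in\mathbb P^1$. It fixes $d_p$ modulo $\Lambda$. There are three possibilities.

1. $\rho(\Gamma_p)$ is trivial, or is generated by a reflection exchanging two basis vectors. Then $d_p\in\Lambda_{\mathbb Q}^{\Gamma_p}+\Lambda$.
2. $\rho(\Gamma_p)$ is generated by $\mathrm{diag}(1,-1)$ in some basis. Then $d_p\in\Lambda_{\mathbb Q}^{\Gamma_p}+(\mathbb Z\oplus\frac12\mathbb Z)$.
3. $\rho(\Gamma_p)$ contains $-1$ or a rotation $\omega$ of order $3$. Then $\delta(p)$ is $2$-torsion or is fixed by $\omega$, respectively.

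Subtract from $d$, orbit by orbit, a $\Lambda_{\mathbb Q}$-divisor invariant under the linear action of $\Gamma$. In this way we arrange that $d_p\in\Lambda$ in case 1 and $d_p\in\mathbb Z\oplus\frac12\mathbb Z$ in case 2. The new divisor $d$ is still fixed by the affine action. However, its degree $e\in\Lambda_{\mathbb Q}^\Gamma$ may be nonzero.

Suppose that $e\ne0$. Then $\rho(\Gamma)$ is trivial or generated by one reflection, and the normalisation just made gives $e\in\Lambda$. Let $\kappa$ be the divisor of a nonzero $\Gamma$-invariant rational $1$-form on $\mathbb P^1$. Then $d+\frac e2\otimes\kappa$ is a fixed point of degree zero with coefficients in $\frac12\Lambda$, and we are done.

Suppose that $e=0$ and $2\delta(p)\ne0$ for some $p$. Then $\rho(\Gamma_p)$ contains $\omega$ but not $-1$. So $W$ is hexagonal, and each of its reflections exchanges two basis vectors. If $\omega\delta\ne\delta$, there is therefore a point $q$ such that $\rho(\Gamma_q)$ contains $-1$ but not $\omega$.

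The kernel of $\Gamma\to\mathrm{PGL}_2$ lies in $\Gamma_p\cap\Gamma_q$, so it contains no nontrivial rotation. It is normalised by $\omega$, and is thus trivial. Hence $\Gamma$ is a finite subgroup of $\mathrm{PGL}_2$. Its quotient $\rho(\Gamma)$ is cyclic of order $6$ or dihedral of order $12$, so $\Gamma$ is cyclic or dihedral.

As $3$ divides $|\Gamma_p|$, the group $\Gamma_p$ is all of $\Gamma$ in the cyclic case, and is the cyclic subgroup of index two in the dihedral case. In both cases $\rho(\Gamma_p)$ is cyclic of order $6$. It thus contains $-1$, a contradiction. ∎

**Proposition 7.2.** *Every algebraic group with identity component $\mathbb G_m^2$ is conjugate into a group of family 5 or 6, or into a non-toral reductive group. The groups of family 6 are maximal.*

*Proof.* We go through the groups of Lemma 7.1 that are not in family 6.

* If $\delta=0$, the group normalises $\mathrm{PGL}_2$ acting on $t$.
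* If $\delta$ is supported at two points, take them to be $0,\infty$. The group then normalises $\mathbb G_m^3$, a case treated above.
* If $2\delta=0$ and the support has three points, the three values are distinct. The group lies in $\mathrm{Aut}(Q)$ or $\mathrm{Aut}(\mathrm{Fl})$.
* If $W$ is square and exactly one coordinate of $\delta$ vanishes identically, the group normalises $\mathrm{PGL}_2$ acting on the corresponding $u_i$.
* If $W$ is hexagonal, $2\delta=0$, and the image of the group in $W$ does not contain $\omega$, then this image lies in a conjugate of the square group. This reduces us to the square case.

This proves the first assertion.

Now let $G=G(W,\delta)$ belong to family 6. It has an element $g$ acting trivially on $\mathbb P^1$ and by $-1$ or $\omega$ on $\Lambda$. The only fixed point of $g$ is $d$. Moreover, the image of $G$ in $\mathrm{GL}(\Lambda)$ contains either $\omega$ or all diagonal sign matrices. So $W$ is the only maximal finite subgroup containing this image.

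We claim that a reductive group $R$ with $G\subset R\subset N(T)$ equals $G$. The kernel $R_1$ of its action on $\mathbb P^1$ is reductive. Its identity component lies in the commutative group $T(\mathbb C(t))$, so it is a torus with two-dimensional orbits. Thus $R_1^\circ=T$.

The finite group $R_1/T$ has a fixed point, which must be $d$. As $R_1$ is normal, $R$ fixes $d$. Its image in $\mathrm{PGL}_2$ preserves $\mathrm{supp}\,\delta$ and is therefore finite. Its image in $\mathrm{GL}(\Lambda)$ is then finite too, so lies in $W$. This proves the claim.

In particular, a torus commuting with $G$ lies in $T$. It is centralised by $g$, so it is trivial. By Lemma 2.1, every algebraic overgroup $H$ of $G$ is reductive. The claim gives $N_H(T)=G$, so $T$ is a maximal torus of $H$.

If $H\ne G$, then $H$ is non-toral, and we may enlarge it to a group of Proposition 6.1. Then $G$ is one of the torus normalisers listed before Lemma 7.1. Each of those has a fixed point whose $\delta$ is $2$-torsion with at most three points in its support, or has diagonal image and a vanishing coordinate. None belongs to family 6. ∎

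## 8. Proof of Theorem B, and one-dimensional groups

The listed groups are maximal by Proposition 6.2 and §7.

By Proposition 6.1, (6.1) and §7, every reductive subgroup of dimension at least $2$ lies in a listed group or in a connected algebraic group. Together with Proposition 5.1, this shows that every disconnected maximal subgroup of dimension at least $2$ is listed.

Let $H$ be maximal connected. It is not a torus, since every torus of $\mathrm{Cr}_3$ is conjugate into $\mathrm{PGL}_2^3$. If $H$ is not maximal, it has a proper finite extension. This extension lies in no connected algebraic subgroup. By Propositions 5.1 and 6.1 it lies in a listed group, whose identity component must be $H$.

This proves the statement about connected maximal subgroups. With (U), it also shows that every connected algebraic subgroup lies in a maximal algebraic subgroup. Hence so does every reductive subgroup of dimension at least $2$.

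It remains to check the statement about conjugacy. The groups in families 1–4 are distinguished by their identity components and by the generic orbits of the simple factors of a Levi subgroup. The table of normalisers in §6 recovers $\Phi$, $(C,\iota)$ and $F$. In family 5, the lattice with its group action is an invariant.

In family 6, a conjugating element normalises $T$, and we saw that the group determines $d$ and $W$. Since $W$ is its own normaliser in $\mathrm{GL}(\Lambda)$, the conjugacy class determines $\delta$ up to $W\times\mathrm{PGL}_2$. ∎

We finish by showing that the one-dimensional maximal subgroups form a much larger class.

**Proposition 8.1.** *Let $Z$ be a minimal surface of general type with an involution $\iota$ such that $Z/\iota$ is rational. Then the group*
$$G=\big((\mathbb G_m\rtimes\mathbb Z/2)\times\mathrm{Aut}(Z,\iota)\big)/\langle(-1,\iota)\rangle,$$
*acting on $(\mathbb G_m\times Z)/(-1,\iota)$, is maximal in $\mathrm{Cr}_3$. Its conjugacy class determines $(Z,\iota)$.*

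*Proof.* Write $k=\mathbb C(Z/\iota)$ and $\mathbb C(Z)=k(\sqrt f)$. The threefold has function field $k(y)$. The kernel of the action of $G$ on $k$ is generated by $T=\mathbb G_m$ and $\tau:y\mapsto f/y$. This kernel determines $f$ modulo squares, and hence determines $(Z,\iota)$.

A reductive group between $G$ and $N(T)$ has the same kernel. It therefore preserves $f$ modulo squares, and so equals $G$. As in Proposition 7.2, if $G$ is not maximal then it is the torus normaliser in a group of rank one from Proposition 6.1.

In type (a), $f$ would be a square. In type (c), we would have $f=x_0^2-g(t)$, so $Z$ would be rational. In type (d), the normaliser modulo $T$ acts faithfully on the quotient $(\mathbb P^1\times\mathbb P^1)/F$, so $\tau$ could not exist. ∎
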